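# TSP, Steiner Tree and Steiner Forest in Hyperfinite Metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We introduce a condition on metric spaces, *hyperfiniteness*, that concerns one distance scale at a time. It holds for doubling metrics, minor-free graphs and graphs of bounded highway dimension. We prove that in a hyperfinite metric, after contracting edges of total length ε·MST, all Steiner tree costs are approximated within 1+ε by a graph of constant treewidth. This gives deterministic efficient approximation schemes for TSP, Steiner tree and Steiner forest. In particular, we obtain the first polynomial-time schemes for Steiner forest in minor-free graphs, and for Steiner tree and Steiner forest in bounded highway dimension. The pairwise version of the condition is necessary and sufficient for the pairwise version of the structure theorem.

## 1. Introduction

An EPTAS is a (1+ε)-approximation algorithm with running time g(ε)n^{O(1)}, where n is the input size and the exponent does not depend on ε. By TSP we mean subset TSP: find a shortest closed walk through a given set of terminals.

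### 1.1 Previous results

Approximation schemes for network design have been developed separately for three kinds of metrics.

**Doubling metrics.** TSP has a PTAS [BGK] and an EPTAS (see [BBGH]). Steiner forest has a PTAS [CHJ] and a near-linear time scheme [BG].

**Planar and minor-free graphs.** Klein's method [K] builds a light spanner and then contracts a cheap edge set to reach bounded treewidth. In planar graphs it gives EPTASes for TSP, Steiner tree [BKM] and Steiner forest [BHM1, EKM]. In minor-free graphs it gives an EPTAS for TSP [DHK, BLW, CFKL], but no light spanner for the Steiner problems was known.

For Steiner tree in minor-free graphs, Cohen-Addad [C] gave a quasi-polynomial scheme. In November 2026, Le [L] gave the first PTAS, also for the prize-collecting version. It is randomized and uses an embedding into treewidth O(log n/ε), so its exponent depends on ε. At that treewidth the known schemes for Steiner forest take quasi-polynomial time.

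**Highway dimension.** Abraham, Fiat, Goldberg and Werneck [AFGW] require that h vertices hit all shortest paths longer than r in any ball of radius 4r. With 4 replaced by a larger constant, TSP and Steiner tree have quasi-polynomial schemes [FFKP]. Feldmann and Filtser [FF] relaxed that version to approximate shortest paths, so that it includes doubling metrics, and gave an EPTAS for TSP. No PTAS for the Steiner problems was known under their definition. For the original constant 4, I know of approximation schemes only when h=1 [DFKK].

### 1.2 New results

Let (X,d) be a finite metric space. We use the following terms.

- A *walk* is a sequence of points. Its *steps* are the consecutive pairs, and its length is the sum of their distances.
- A *network* is a multigraph whose vertices sit at points of X, not necessarily distinct. The length ℓ of an edge is the distance between its ends.
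- St(Q) is the cost of an optimal Steiner tree for Q in X.
- If F is a set of edges of a network H, then St_{H/F} and d_{H/F} denote Steiner cost and distance after contracting F.

A set S⊆X of *hubs* **ρ-serves** a step xy if

$$d(x,S)+d(y,S)\le d(x,y)+\rho .$$

**Definition.** A class 𝒳 of finite metrics is **hyperfinite** if for all δ,η>0 there is an M with the following property. For every X∈𝒳, N⊆X and t>0, there are a set S⊆X with |S|≤η|N| and a partition of N into parts of size at most M, such that every walk in X of length at most t between different parts has a step that is δt-served by S.

The class is **weakly hyperfinite** if this is required only of walks with one step. Either property holds **effectively** if M is computable, and S and the partition can be found in time g(δ,η)n^{O(1)}.

**Theorem 1 (structure).** Let 𝒳 be hyperfinite and ε>0. There is a w such that for every X∈𝒳 and K⊆X there are a network H containing K and a set F⊆E(H) with

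1. ℓ(F) ≤ ε·MST(K);
2. tw(H/F) ≤ w;
3. St_{H/F}(Q) ≤ (1+ε)St(Q) for every Q⊆K.

If 𝒳 is effectively hyperfinite, H and F can be computed in time g(ε)n^{O(1)}. Moreover, a class is weakly hyperfinite **if and only if** this statement holds for every ε with item 3 restricted to |Q|=2.

**Theorem 2 (algorithms).** On every effectively hyperfinite class there are deterministic EPTASes for TSP, Steiner tree, Steiner forest, prize-collecting TSP and prize-collecting Steiner tree.

**Theorem 3 (examples).** The following classes are effectively hyperfinite:

- metrics of bounded doubling dimension;
- weighted graphs excluding a fixed minor;
- graphs of bounded highway dimension in the original sense of [AFGW];
- graphs of highway dimension h(·) in the sense of [FF], where h(ε) is finite for all ε>0.

In the last case we follow the convention of [FF] that the hub sets are computable in polynomial time. Without it, exhaustive search still gives a PTAS.

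To my knowledge, these theorems give the first:

- PTAS for Steiner forest in minor-free graphs;
- deterministic PTAS, and EPTAS, for Steiner tree in minor-free graphs;
- PTAS for Steiner tree and Steiner forest in bounded highway dimension;
- PTAS for TSP under the original definition of highway dimension.

The examples share one property: they have small hub labels for all short walks. A class has **label growth φ** if, for all t>0 and integers κ≥1, the points of each of its spaces have labels 𝓛(x)⊆X of size at most φ(κ) such that every walk of length at most t from x to y≠x has a step that is (t/κ)-served by a single point of 𝓛(x)∩𝓛(y).

**Theorem 4 (threshold).** Label growth e^{o(κ)} implies hyperfiniteness. It therefore gives the schemes of Theorem 2 if the labels are computable in polynomial time. In contrast, for every β>0, Steiner tree is APX-hard on a class with polynomial-time computable labels of growth O_β(e^{βκ}).

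Our dependence on ε is large, and we do not improve the running times of existing specialized EPTASes. The method does not cover k-MST, which [L] solves in minor-free graphs.

### 1.3 Method and credit

Section 2 shows that a walk in *any* metric looks like a line around most of its points at most scales. The exceptions, weighted by their scale, sum to a constant times the length of the walk. Hyperfiniteness is then needed only at the exceptions and in dense regions. Section 3 uses this to build a light Steiner spanner. Section 4 uses it again to prove a contraction decomposition without any topology.

The two-stage plan is Klein's [K]. Lemma 5 is in the spirit of Jones's traveling salesman theorem [J] and of the potential arguments for light spanners [BLW, LS]. Charging repairs to dense regions comes from [BGK] and is also used in [FF]. The word "hyperfinite" is borrowed from bounded-degree graphs [E].

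Throughout, B(x,r) is the closed ball, a *scale* is a number 2^j with j∈ℤ, and a set is *r-separated* if its pairwise distances exceed r. We may assume ε,δ,η<1.

## 2. A walk is mostly flat

Fix a walk γ of length W>0, and let V be its set of points. A subwalk is *r-straight* if

$$d(a,b)+d(b,c)\le d(a,c)+r$$

whenever a,b,c occur on it in this order. A point v∈V is **(L,r)-flat** if:

- **(F1)** Every step with an end in B(v,Lr) has length at most r.
- **(F2)** Some r-straight subwalk passes within r of every point of V∩B(v,Lr).
- **(F3)** For some p∈V, the 1-Lipschitz function f=d(p,·) satisfies d(x,y)≤|f(x)−f(y)|+r for all x,y∈V∩B(v,Lr).

Flatness can be tested in polynomial time. If v is (2L,r)-flat, then every point of V∩B(v,Lr) is (L,r)-flat.

**Lemma 5.** Let L≥2. For each scale r≤W, let N_r⊆V be an r-separated set of points that are not (L,r)-flat. Then

$$\sum_r r\,|N_r|=O(L\log L)\,W .$$

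*Proof.* For s>0 define two potentials.

- Φ(s) is the least sum of diameters over partitions of the steps into *groups*, where each group is a single step or has diameter at most s. The diameter of a group is that of the set of ends of its steps.
- Ψ(s) is the least sum of end-to-end distances over divisions of γ into consecutive subwalks, where each subwalk is a single step or has diameter at most s.

Both are nonincreasing and lie in [0,W].

Fix r and put s=r/128 and D=2Lr. Fix optimal solutions for Φ(s) and Ψ(s), and write

$$\Delta\Phi=\Phi(s)-\Phi(8D),\qquad \Delta\Psi=\Psi(s)-\Psi(8D).$$

A *breakpoint* is an end of γ or an end of a step longer than s. Let b_r be their number.

If a subwalk joins p to q, the groups containing its steps have total diameter at least d(p,q). Indeed, they contain a chain of distinct, consecutively intersecting groups from p to q.

In particular, suppose x∈V has no breakpoint within 17s. Follow γ from x until it first leaves B(x,16s). The groups containing these steps lie in B(x,18s) and have total diameter at least 16s. Call them the *groups of x*.

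Call a point v∈V

- *broken* if B(v,D) contains a breakpoint;
- *bent* if some subwalk inside B(v,D) is not 8s-straight;
- *crowded* if it is not broken and the groups meeting B(v,D) have total diameter at least 2D+4s.

**A point v with none of these properties is flat.** Property (F1) holds because v is not broken. Let π be a maximal subwalk inside B(v,D) through an occurrence of v. Its ends p,q are farther than D−s from v. Since π is 8s-straight, d(p,q)≥2D−10s.

Suppose x∈V∩B(v,D/2) is farther than 18s from π. Then the groups of x differ from the groups containing steps of π. Together they have total diameter at least 2D+6s, so v is crowded, a contradiction. This proves (F2).

Let f=d(p,·). Straightness gives d(a,b)≤|f(a)−f(b)|+8s for a,b on π. Moving each of a,b by at most 18s raises the error to at most 80s≤r. This proves (F3).

**Counting.** Let Q be a maximal 3D-separated subset of N_r. At most b_r of its points are broken.

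For a crowded v∈Q, merge the groups meeting B(v,D). Each has diameter at most s, so the merged group has diameter at most 2D+2s. This saves at least 2s.

For a bent v∈Q, take a,b,c witnessing this. Move a and b back, and c forward, to the nearest division points of the optimal division. Each moves by at most s. Merging the subwalks between the new a and the new c saves at least 8s−6s=2s.

These changes stay within the disjoint balls B(v,D+s). Hence

$$2s|Q|\le 2s\,b_r+\Delta\Phi+\Delta\Psi .$$

At most b_r points of N_r have a breakpoint within 17s. The groups of the remaining points are all distinct. Assign each remaining point to a point of Q within 3D. Starting again from the optimal partition, merge all groups assigned to the same point of Q. The merged groups have diameter at most 8D, so

$$16s(|N_r|-b_r)-8D|Q|\le\Delta\Phi .$$

The two inequalities give r|N_r|=O(L)(r b_r+ΔΦ+ΔΨ).

Now sum over r. A step of length z creates breakpoints only when r<128z, so Σ r b_r=O(W). Since 8D/s=2048L, the sums of ΔΦ and ΔΨ telescope to O(log L)W. ∎

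## 3. A light Steiner spanner

**Proposition 6.** Let 𝒳 be hyperfinite and ε>0. There is a C such that for every X∈𝒳 and K⊆X there are a connected network G containing K and a set F₁⊆E(G) with

$$\ell(G)\le C\,\mathrm{MST}(K),\qquad \ell(F_1)\le\varepsilon\,\mathrm{MST}(K),$$

and St_{G/F₁}(Q)≤(1+ε)St(Q) for all Q⊆K. The vertices of G are distinct points. If 𝒳 is only weakly hyperfinite, the same holds for |Q|=2.

*Proof.* By Borchers and Du [BD], every Q has subsets Q_i of size at most k that form a connected hypergraph on Q and satisfy

$$\sum_i \mathrm{St}(Q_i)\le\bigl(1+1/\lfloor\log_2k\rfloor\bigr)\mathrm{St}(Q).$$

So, after rescaling ε, it suffices to treat |Q|≤k for a fixed k≥2. In the weak case take k=2.

Let L be a power of 4, large in terms of k and ε. Let γ be a walk that lists K once and has length W≤2MST(K). Put its steps into G.

**Chords.** Start with the division of γ into single steps. For each scale λ in increasing order, merge two consecutive pieces as long as some such pair has a union of diameter at most λ. Call the resulting division 𝒫_λ. Each of its pieces is a single step or has diameter at most λ. Any two consecutive pieces together have diameter greater than λ.

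Give each piece a value, initially its length. Suppose pieces of total value z merge into a piece with ends a,b. If z>(1+ε/2)d(a,b), add the chord ab to G and give the new piece value d(a,b). Otherwise give it value z.

The ends a,b of every piece are then joined in G by a path of length at most (1+ε/2)d(a,b). Each chord lowers the total value by at least ε/2 times its length. So the chords have total length at most 2W/ε.

**Trees and hubs.** Let d_min be the smallest distance in K. For each scale r∈[d_min/L, W], let N_r be a maximal r-separated set of points that are not (L,r)-flat. Apply hyperfiniteness to N_r with t=Lr, δ=1/L, and an η chosen below. This gives hubs S_r and parts of size at most M.

Add to G and to F₁ a spanning forest of the graph on S_r that joins hubs at distance at most 3t. For every nonempty set P of at most k points in one part, add to G each of the following trees that has length at most t:

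- an optimal Steiner tree for P;
- the cheapest of the optimal Steiner trees for P∪{s}, over s∈S_r.

The Dreyfus–Wagner algorithm finds each tree in time 3^k n^{O(1)}. Finally, identify vertices at equal points and keep the component containing K.

By Lemma 5, ℓ(F₁)=O(ηL² log L)W. This is at most εMST(K) for small enough η. The trees have total length O(2^M L² log L)W. This proves both length bounds.

**Approximation.** Let 2≤|Q|≤k. We use induction on τ=St(Q). In particular, d_{G/F₁}(x,y)≤2d(x,y) for all x,y∈K with d(x,y)<τ. Choose the scale r with Lr/4<τ≤Lr/2, and put t=Lr. This is one of the scales used above.

*Case 1: no point of Q is (L,r)-flat.* Move each point of Q by at most r to a point of N_r, obtaining Q′. Take an optimal tree for Q′, using the single edge if |Q′|=2. Its length is at most τ+kr≤t.

While the current forest connects two points of Q′ in different parts, the path between them has an edge xy that is r-served by S_r. Delete xy, and join each of x,y to a new leaf at its nearest hub. This happens fewer than k times, so the final forest has length at most τ+2kr≤t.

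If nothing was deleted, G contains an optimal tree for Q′. Otherwise each component contains a hub and a nonempty subset of Q′ lying in one part. So G contains a tree, no longer than that component, joining this subset to some hub. These hubs are within t of Q′, hence within 3t of one another, and F₁ connects them.

In both situations St_{G/F₁}(Q′)≤τ+2kr. By induction, attaching Q to Q′ costs at most 2kr. The total is at most (1+16k/L)τ.

*Case 2: some v∈Q is (L,r)-flat.* Then Q⊆B(v,Lr). For each point of Q, choose a position within distance r on the subwalk given by (F2). Let σ run from the first of these positions to the last.

The diameter of an r-straight walk exceeds its end-to-end distance by at most 2r. So diam σ≤τ+4r.

Put λ=r√L, and let m₀,…,m_p be the division points of 𝒫_λ on σ. There is at least one: otherwise diam σ≤λ and τ≤k(λ+2r), which is false for large L. Hence every point of σ is within λ of some m_i.

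Two consecutive pieces have diameter greater than λ, so d(m_i,m_{i+2})≥λ−2r. Applying straightness repeatedly to m₀,m₂,m₄,… gives

$$\lfloor p/2\rfloor(\lambda-3r)\le\tau+4r .$$

Thus p=O(√L). Straightness also gives

$$\sum_i d(m_{i-1},m_i)\le d(m_0,m_p)+pr\le\tau+O(r\sqrt L).$$

The steps and chords connect the m_i at cost at most 1+ε/2 times this sum. By induction, attaching Q costs at most 2k(λ+r). The total is at most (1+ε/2+O(k/√L))τ.

For large L, both cases give at most (1+ε)τ. ∎

## 4. Contraction decomposition

**Proposition 7.** Let 𝒳 be weakly hyperfinite and ε>0. There is a w with the following property. Let G be a connected network in X∈𝒳 whose vertices are distinct points. Then there are a network H containing V(G) and a set F⊆E(H) with

$$\ell(F)\le\varepsilon\,\ell(G),\qquad \mathrm{tw}(H/F)\le w,$$

and d_{H/F}(u,v)≤(1+ε)d(u,v) for every edge uv of G.

Write V=V(G) and W=ℓ(G), and assume |V|≥2. Let α be a sufficiently small power of 2. We obtain ℓ(F)=O(α)W and stretch 1+α, which suffices. In this section O(·) hides only absolute constants.

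The construction passes through the scales from small to large. It replaces flat, light regions by single edges. It cuts off the remaining regions and breaks them up using hubs.

### 4.1 Scales and the skeleton

Let γ traverse every edge of G twice, and put L=1024/α². For each scale r≤2W, let N_r be a maximal r-separated set of points of V that are not (2L,r)-flat. Let n_r be |N_r| plus the number of edges of G longer than r. By Lemma 5, Σ r n_r≤C′W with C′=C′(α).

Choose an integer m≥C′/α³ such that Λ=2^m is at least 210/α². Split the scales by their exponent modulo m, and take the class with the smallest sum. From it we obtain scales r₀<…<r_I with consecutive ratio Λ such that, for R_i=r_i/α²,

$$\sum_i R_i\,n_{r_i}\le\alpha W. \tag{1}$$

We choose the range so that R₀ is below the smallest distance in V and R_I>W/Λ.

Start with H=G and F=∅. We change H in only two ways. We *buy* an edge by adding it to both H and F. We *reroute* an edge of G as described in Step 3.

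We also maintain a multigraph Γ, the *skeleton*, initially G. It undergoes the same changes. In addition, we contract bought edges in Γ, delete pieces from it, and insert *virtual* edges, which do not belong to H.

After round i, the vertices of Γ lie in V and its edges are of three kinds:

- **(I1)** *Original* edges. These are exactly the edges of G longer than R_i.
- **(I2)** Bought edges, of length at most 7R_i.
- **(I3)** Virtual edges, of length between R_i and 210R_i. Only O(1) of them have an end in any one ball of radius 250R_i.

Each edge then has *weight* ω(e)=max(ℓ(e),R_i). Let ω_i be the total weight. The invariants hold for i=0, with ω₀=W.

### 4.2 One round

Consider round i+1. Write R=R_{i+1}, r=α²R and R′=R_i=R/Λ. "Flat" now means (L,r)-flat, and Lr=1024R. Since 210R′≤r, every skeleton edge with an end within 1024R of a flat point has length at most r.

Classify the skeleton's vertices at the start of the round.

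- A vertex x is *regular* if it is flat and the edges with an end in B(x,200R) have total weight at most R/α. There are then at most Λ/α such edges.
- A flat vertex that is not regular is *heavy*.
- A vertex is *calm* if it is farther than 250R from every irregular vertex.

**Step 1: create gates.** Let Y be a maximal 40R-separated set of calm vertices. For a flat point y, let f_y be the function in (F3), shifted so that f_y(y)=0.

Fix y∈Y. An edge *crosses* a threshold θ if both ends lie in B(y,1024R) and their f_y-values lie on opposite sides of θ. We use only thresholds that are not values of f_y on V.

If some θ∈(−2R,2R) is crossed by at most one edge, change nothing at y. Otherwise we *thin* the skeleton at y, as follows.

The integral over (−2R,2R) of the number of crossing edges is at most R/α. So there are thresholds θ⁻∈(−2R,−R) and θ⁺∈(R,2R), each crossed by at most 1/α edges. Let U be the set of skeleton vertices in B(y,1024R) with θ⁻<f_y<θ⁺. By (F3), U⊆B(y,3R). Every edge leaving U crosses θ⁻ or θ⁺.

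Let Z^± be the set of ends in U of the edges crossing θ^±. These two sets are nonempty and disjoint, and each has diameter at most 2r. Buy a star on Z^± centered at some z^±∈Z^±, and contract it into z^±. This costs at most 4αR in total.

The contractions move one end of each edge leaving U by at most 2r. Add 2r to the weight of each such edge, so that weights still dominate lengths. Then replace everything inside U by one virtual edge z⁻z⁺, weighted by its length.

Every threshold in (θ⁻+r,θ⁺−r) was crossed by at least two deleted edges. So the total weight drops by at least

$$2(\theta^+-\theta^--2r)-(\theta^+-\theta^-+r)-4\alpha R\ \ge\ R. \tag{2}$$

The changes at y take place in B(y,4R), and the new or moved edges have length at most 5R. So changes at different points of Y do not interfere.

Each y∈Y now has a threshold θ_y∈(−2R,2R) crossed by at most one edge e_y. After a thinning we take θ_y near 0 and e_y=z⁻z⁺. If e_y exists, choose one of its ends as the *gate* z_y. Both ends of e_y lie within 3R of y.

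We will use the following fact.

> **(∗)** Let y∈Y. If a skeleton path inside B(y,1024R) has ends u,v with d(u,v)≥max(d(u,y),d(v,y))+3R, then it contains the gate z_y.

Indeed, (F3) gives |f_y(u)−f_y(v)|>max(|f_y(u)|,|f_y(v)|)+2R. So one of the two values exceeds 2R and the other is below −2R. The path therefore crosses θ_y.

**Step 2: replace regions between gates.** Consider the components of the skeleton minus the gates. Call a component *inner* if it contains a vertex v farther than 400R from every irregular vertex.

*Claim A.* Such a component lies in B(v,100R) and is adjacent to at most two gates.

*Proof.* The vertex v is regular, so all edges with an end in B(v,1024R) now have length at most 5R.

Suppose a path in the component starts at v and leaves B(v,100R). Stop it at its first vertex u outside this ball. Changing the sign of f_v if necessary, f_v(u)>99R. So the path has a vertex x with 47R≤f_v(x)≤53R. Then

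$$d(v,x)\le54R,\qquad d(x,u)\le d(u,v)-46R.$$

The vertex x is calm, so some y∈Y lies within 40R of it. Both d(y,v) and d(y,u) are at most d(u,v)−6R. By (∗) the path contains a gate, a contradiction.

Suppose three gates z_a,z_b,z_c are adjacent to the component. Then a,b,c∈B(v,108R). Order them so that g₁=f_v(b)−f_v(a) and g₂=f_v(c)−f_v(b) are nonnegative. By (F3), both exceed 39R. We have

$$d(z_a,z_c)\ge g_1+g_2-6R,\qquad d(z_a,b)\le g_1+4R,\qquad d(z_c,b)\le g_2+4R.$$

By (∗), a path from z_a to z_c through the component contains z_b, a contradiction. ∎

Delete every inner component together with its incident edges. If it was adjacent to two gates, join them by a virtual edge, unless this step has already done so.

The length of this edge lies in [34R,210R] and is at most the deleted weight. Each deleted piece has at most Λ/α edges, because v is regular and each thinning replaced at least one edge by one edge.

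The new virtual edges satisfy (I3). To see this, take a ball of radius 250R containing a gate z_y. Any new edge with an end in this ball joins gates of two points of Y∩B(y,716R). The f_y-values of such points differ pairwise by more than 39R, so there are O(1) of them.

**Step 3: cut off the rest.** Let A be the graph formed by all remaining skeleton edges, except the virtual edges of Step 2 and the original edges longer than R. Its edges have length at most 5R, so none joins two gates. Each therefore has an end in a component that is not inner. Hence every vertex of A is within 405R of an irregular vertex.

*Claim B.* An R-separated set P⊆V(A) has size at most n_r+O(αω(A)/R).

*Proof.* At most |N_r| points of P fail to be (2L,r)-flat, since each such point is within r of N_r. For any other point of P, the irregular vertex within 405R is flat, and hence heavy.

If x is heavy, the edges with an end in B(x,200R) have weight more than R/α. They are untouched by Steps 1 and 2, so they lie in A. A maximal 401R-separated set of heavy vertices therefore has at most αω(A)/R members. The balls of radius 806R around its members cover the remaining points of P. By (F3), each ball contains O(1) of them. ∎

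Declare the following vertices of A to be *anchors*:

- the points of a maximal R-separated subset of V(A);
- the ends of original edges longer than R;
- the ends of the edges e_y.

The anchors of the last kind form a union of two R-separated sets. So Claim B shows that there are O(n_r+αω(A)/R) anchors. Every vertex that A shares with other skeleton edges is an anchor.

Buy a spanning forest of the graph that joins anchors at distance at most 7R. Each vertex of A is within R of an anchor, and the edges of A have length at most 5R. So all anchors within R of one component of A lie in the same tree T of this forest. Let A_T be the union of the components associated with T.

Apply weak hyperfiniteness to V(A_T), with t=R and δ=η=α/Λ. Let M be the resulting bound on part sizes, and let s_u denote a hub nearest to u.

Consider an edge uv of A_T whose ends lie in different parts and are not anchors. Step 1 neither created nor moved it, since all such edges are incident with an end of some e_y. Thus its length is at most R, and

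$$d(u,s_u)+d(v,s_v)\le d(u,v)+\alpha R'. \tag{3}$$

For each hub arising in this way, create a new vertex at the hub and buy an edge of length at most 3R from it to T. Then treat uv according to its kind.

- **Original.** *Reroute* it: replace it by the edges us_u and vs_v. Bought edges connect the two hubs, and d(u,v)>R′. So (3) gives d_{H/F}(u,v)≤(1+α)d(u,v).
- **Bought.** Buy us_u, at cost at most 8R′≤8ω(uv).
- **Virtual.** Buy us_u, at cost at most 211R′. By (I3), this happens O(1) times per hub.

Call A_T, with these changes, the *piece of T*. Identify its anchors to one vertex and contract its newly bought edges. Every edge not incident with the resulting vertex lies within one part. So the resulting graph has treewidth at most M.

Delete each piece from the skeleton, keeping the anchors and their forest. Invariants (I1)–(I3) now hold for round i+1.

### 4.3 Cost and stretch

Suppose the round performs p thinnings, and put a=pR+ω(A). The anchor forest has weight at most c(Rn_r+αa), for an absolute constant c. Step 2 does not increase the weight. With (2), this gives

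$$\omega_{i+1}\le\omega_i-a+c(Rn_r+\alpha a).$$

Take α≤1/(2c) and sum over the rounds. By (1), every ω_i is at most 2W, and the values a sum to at most 3W. We can now bound all purchases.

- The stars of Step 1 cost at most 4αa per round, hence O(αW) in total.
- The anchor forests have total weight O(αW).
- Each forest edge stays in the skeleton for one further round only. So the purchases in the case "Bought" also total O(αW).
- The number of hubs in a round is at most η|V(A)|≤2ηω(A)/R′=2αω(A)/R. Each hub costs O(R), including the case "Virtual". This totals O(αW).

Thus ℓ(F)=O(α)W. Each edge of G is either kept in H or rerouted once, so the stretch is at most 1+α.

### 4.4 Treewidth

View the construction as a sequence of single operations. Let H_j be the skeleton after operation j, with all later purchases and reroutings applied to it, but no later contractions, deletions or virtual edges. Then H₀=H. The last H_j is the final skeleton, which has at most 2W/R_I≤2Λ edges.

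Put w=M+2Λ/α+2. We show tw(H_j/F)≤w by backward induction. A purchase, a rerouting or the contraction of a bought edge does not change H_j/F. It remains to undo a deletion. Deleted vertices take no part in later operations.

A piece deleted in Step 1 or 2 has at most Λ/α edges and at most two attachment vertices. If there are two, a virtual edge joins them in H_{j+1}, so they are equal or adjacent in H_{j+1}/F. Gluing the piece back therefore keeps the treewidth at most w, and H_j/F is a minor of the result.

A piece deleted in Step 3 is attached only to the bought tree T, which is a single vertex of H_{j+1}/F. So H_j/F is obtained by gluing on a graph of treewidth at most M at one vertex.

This proves Proposition 7. ∎

## 5. Proofs of Theorems 1 and 2

### The structure theorem

Apply Proposition 6 with ε/3, obtaining G, F₁ and a constant C≥1. Apply Proposition 7 to G with ε/(3C), obtaining H and F.

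For each edge of F₁, add to F the edges of a shortest path between its ends in H/F. This costs at most 2ℓ(F₁) and cannot increase the treewidth. Now ℓ(F)≤εMST(K). Steiner costs grow by a factor of at most (1+ε/3)²≤1+ε.

The number of scales is at most g(ε) times a polynomial in the input size, so the running time is as claimed. For weakly hyperfinite classes, the same argument gives the statement for pairs.

### The converse

Assume the statement for pairs, and fix δ,η,N,t. Treat separately the components of the graph on N that joins points at distance at most t. So we may assume MST(N)≤t|N|. Take H, F and w for K=N and ε=ηδ²/1000.

By the standard separator argument for bounded treewidth, H/F has a set Z of at most η|N|/2 vertices such that each component of (H/F)−Z carries O((w+1)/η) points of N. These components define the parts. Points carried by Z become singleton parts. If u,v lie in different parts and d(u,v)≤t, then

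$$d_{H/F}(u,Z)+d_{H/F}(v,Z)\le d(u,v)+\varepsilon t. \tag{4}$$

Put λ=δt/7 and σ=λ²/(5t). Call a point x *loaded* if the edges of F with an end in B(x,λ) have total length more than σ. Let S consist of

- one point representing each vertex of Z, and
- a maximal 2λ-separated set of loaded points.

The second set has at most 2ℓ(F)/σ≤η|N|/2 points. So |S|≤η|N|.

Let u be as in (4). Take a simple path in H from u to a representative of Z whose edges outside F have total length d_{H/F}(u,Z)≤2t. Stop it at its first loaded vertex, if any. Divide it into segments, ending each segment when it first leaves the λ-ball around its start.

Each segment has length at most σ in F. Each segment but the last therefore has length at least λ/2 outside F. So there are at most 5t/λ segments, and the path has length at most λ in F. Its last vertex is within 2λ of S. Hence

$$d(u,S)\le d_{H/F}(u,Z)+3\lambda .$$

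The same holds for v. With (4), this gives d(u,S)+d(v,S)≤d(u,v)+δt. This completes the proof of Theorem 1. ∎

### The algorithms

We use MST(K)≤2St(K). All problems in Theorem 2 except Steiner forest can be solved exactly in time g(w)n^{O(1)} at treewidth w, by standard dynamic programming.

**Steiner tree.** Solve the problem in H/F and add F. The cost is at most (1+3ε)OPT.

**TSP.** Find an optimal closed walk through K in H/F. By item 3 for pairs, it costs at most (1+ε)OPT. Viewed in H, its edges leave an even number of odd-degree vertices in each component of F. In each component that the walk visits, choose a subset of the edges that corrects these parities. Add that subset once and the component's other edges twice. The result is connected and Eulerian, and the extra cost is at most 2ℓ(F).

**Steiner forest.** We use two known results.

- [BHM1, Theorem 3] In any graph, one can partition the demands in polynomial time into sets D_i, and find trees T_i spanning their terminals, such that Σℓ(T_i)≤(4/ε+2)OPT and ΣOPT(D_i)≤(1+ε)OPT.
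- [FL, Theorem 1] At treewidth w, Steiner forest has a (1+ε)-approximation in time 2^{O((w²/ε)log(w/ε))}n^{O(1)}.

Apply Theorem 1 with ε² to the terminals of each D_i, obtaining H_i and F_i. Item 3, applied to each tree of an optimal forest, shows that the optimum in H_i/F_i is at most (1+ε²)OPT(D_i). Approximate it by [FL] and add F_i. The union of these solutions costs at most

$$(1+\varepsilon)^2(1+\varepsilon^2)\mathrm{OPT}+2\varepsilon^2(4/\varepsilon+2)\mathrm{OPT}=(1+O(\varepsilon))\mathrm{OPT}.$$

**Prize-collecting TSP and Steiner tree.** Guess a root if none is given. By [BHM2, Theorem 4], in any graph one can find in polynomial time a tree through the root, of length at most (6/ε+3)OPT, such that paying the penalties of all vertices outside it raises the optimum by a factor of at most 1+ε.

Apply Theorem 1 with ε² to the vertices of this tree. Solve the problem in H/F, adding up the penalties of identified vertices. Lift the solution as above. This proves Theorem 2. ∎

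## 6. Proofs of Theorems 3 and 4

### 6.1 From labels to hyperfiniteness

A *(t,δ,k)-labeling* assigns a set 𝓛(x)⊆X to each point, with the following property. Every walk from x to y≠x, with steps of length at most t and total length at most kt, has a step that is δt-served by a single point of 𝓛(x)∩𝓛(y).

**Lemma 8.** Suppose that for every δ there is a function φ_δ(k)=e^{o(k)} such that all spaces in 𝒳 have (t,δ,k)-labelings of size at most φ_δ(k), for all t and k. Then 𝒳 is hyperfinite. It is effectively so if φ is computable and the labelings can be computed in time g(δ,k)n^{O(1)}.

*Proof.* Choose k so that φ=φ_δ(k) satisfies

$$(1+\eta/2)^k>1+2\varphi^2/\eta .$$

Let S₀ be the set of points that occur in the labels of more than 2φ/η points of N. Then |S₀|≤η|N|/2.

Define a graph J on N. Two points are adjacent if some walk of length at most t joins them and has no step δt-served by S₀. This graph can be found by shortest path computations.

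Two points at distance at most k in J share a label point outside S₀. So every ball of radius k in J has at most 1+2φ²/η points.

Now use standard ball growing. Around any vertex of J there is a radius j<k whose balls satisfy |B_{j+1}|≤(1+η/2)|B_j|. Make B_j a part. Put the points of B_{j+1}∖B_j into a set S₁, and make each a singleton part. Delete B_{j+1} and repeat. In the end |S₁|≤η|N|/2.

A walk of length at most t between different parts either has an end in S₁, or joins two points that are nonadjacent in J. In both cases S₀∪S₁ serves one of its steps. ∎

Label growth φ gives φ_δ(k)=φ(⌈k/δ⌉). This proves the first assertion of Theorem 4.

### 6.2 Doubling metrics

Put ρ=t/κ and fix a ρ/2-net. Let 𝓛(x) be the set of net points within t+ρ of x. For a walk of length at most t from x to y, the net point nearest to x lies in both labels and ρ-serves the first step. The labels have size O(κ)^{dim}.

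### 6.3 Minor-free graphs

We use the following theorem of Bourneuf and Pilipczuk [BP].

> Given a weighted K_h-minor-free graph and ρ′>0, one can compute in polynomial time a totally ordered partition into clusters of diameter at most ρ′ with the following property. For every t>ρ′, each cluster P *reaches* O_h((t/ρ′)^h) clusters. Here P reaches P′ if some path of length at most t joins them and uses no cluster that precedes P′.

Take ρ′=t/(2κ), and choose a representative in each cluster. Let 𝓛(x) consist of the representatives of the clusters reached by the cluster of x.

Given a walk of length at most t, expand its steps into shortest paths. The earliest cluster, in the given order, that these paths meet is reached from both ends. Its representative is within ρ′ of one of the shortest paths, so it (t/κ)-serves that step. Thus the label growth is O_h(κ^h).

### 6.4 Highway dimension

If d(v,u)+d(u,z)≤4r, then every shortest u–z path lies in B(v,4r). So the definitions of [AFGW] and [FF] both imply the following, with h constant in the case of [AFGW].

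> **(HD)** For all v, r>0 and ε>0, there is a set of at most h(ε) hubs with this property. If d(u,z)>r and d(v,u)+d(u,z)≤4r, then some hub s satisfies d(u,s)+d(s,z)≤(1+ε)d(u,z).

For constant h, these sets can be found by exhaustive search in time n^{O(h)}.

A *λ-component* is a class of points connected by steps of length at most λ. Put h₀=h(1/100).

**Lemma 9.** Let C be a λ-component, v∈C and R₀≥λ. Then C∩B(v,R₀) can be covered by (2R₀/λ)^{O(log(h₀+2))} balls of radius 2.5λ.

*Proof.* Replace R₀ by min(R₀, diam C). It suffices to show that if 2.5λ<R≤diam C, then any set C∩B(p,R) is covered by h₀ balls of radius 0.9R. We then iterate.

Put r=(R+λ)/3, so that r<R/2. Let u∈C∩B(p,R). Some point of C is at distance at least R/2 from u. Walking towards it in C, we find z with r<d(u,z)≤r+λ. Then

$$d(p,u)+d(u,z)\le R+r+\lambda=4r.$$

So (HD), applied to p, r and ε=1/100, gives a hub within 1.01(r+λ)≤0.9R of u. ∎

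We now construct a (t,δ,k)-labeling. Put T=kt. Let λ range over t, 0.9t, 0.9²t, …, down to the first value λ₀≤δt/5.

For each λ and each λ-component C, choose a maximal 5T-separated set P⊆C. For each p∈P, cover C∩B(p,6T) by balls B(c,2.5λ) using Lemma 9. Let S(p,λ) contain each center c, together with the hubs given by (HD) for the center c, radius r=0.9λ and ε=δ.

Define 𝓛(x) to be the union of S(p,λ) over all λ and all chosen points p that lie in the λ-component of x and within 6T of x.

A ball of radius 2.5λ contains at most one point of P. So Lemma 9 also bounds the number of such p. The labels therefore have size at most

$$(h(\delta)+1)\,(2k/\delta)^{O(\log(h_0+2))},$$

which is polynomial in k.

Consider a walk from x to y of length at most T, with steps of length at most t. Let λ be the smallest listed value that is at least its longest step. The walk lies in one λ-component. Take a chosen point p of this component within 5T of x. The walk lies in B(p,6T), so S(p,λ)⊆𝓛(x)∩𝓛(y).

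- If λ=λ₀, a center within 2.5λ₀≤δt/2 of x serves the first step.
- Otherwise the longest step uz has length in (0.9λ,λ]. For a center c within 2.5λ of u, we have d(c,u)+d(u,z)≤3.5λ≤4(0.9λ). So a hub serves this step with error at most δλ≤δt.

Lemma 8 now completes the proof of Theorem 3. ∎

### 6.5 Exponential growth is not enough

We use the usual reduction from vertex cover, which is APX-hard on cubic graphs [AK]. Fix an integer m≥1. Given a cubic graph G₀, subdivide each edge 2m times to obtain G₁. Then

$$\mathrm{vc}(G_1)=\mathrm{vc}(G_0)+m|E(G_0)|.$$

Subdivide each edge of G₁ once more to obtain G₂, and make these new vertices terminals. Add a terminal o adjacent to all vertices of G₁. Give all edges length 1.

The nonterminals of any Steiner tree form a vertex cover of G₁, and every vertex cover yields a Steiner tree. So the optimum is

$$|E(G_1)|+\mathrm{vc}(G_1)=\mathrm{vc}(G_0)+(3m+1)|E(G_0)|.$$

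Since |E(G₀)|≤3vc(G₀), these instances are APX-hard for each fixed m.

Every point is within distance 2 of o. If t/κ≥4, the label {o} therefore works for all points.

Otherwise t<4κ. Put 𝓛(o)={o}. For x≠o, let 𝓛(x) consist of o and the ball of radius t around x in G₂. Expand a walk of length at most t from x to y into shortest paths. If they meet o, then o serves a step. If they do not, then x lies in both labels and serves the first step.

The labels have size O(m·2^{t/(4m)})=O(m·2^{κ/m}). Taking m≥1/β completes the proof of Theorem 4. ∎
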